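\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=(\roman*),itemsep=1pt,topsep=3pt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\poly}{poly}

\title{A $(5/4+\eps)$-Approximation for Tree and Connectivity Augmentation:\\
Local Search with Learned Prices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Connectivity Augmentation Problem (CAP) asks for a smallest set of candidate links
whose addition raises the edge-connectivity of a given graph by one. The best
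approximation factor known for it is $1.393$, due to Cecchetto, Traub, and Zenklusen. For
the special case of the Tree Augmentation Problem (TAP), a recent preprint of Kortsarz
gives $4/3$, and for leaf-to-leaf instances the best factor is $1.29$.

We present a deterministic $(5/4+\eps)$-approximation algorithm for CAP, which improves on
all three results. After the known reduction to instances made of simple pieces, we recast
the problem as a set packing problem in which each piece chooses which of its vertices may
be packed. We attack this problem by a local search whose potential function assigns a price
to every terminal. The search is run a constant number of times, and the prices are learned
from the earlier runs.
\end{abstract}

\section{Introduction}

A basic task in network design is to make an existing network survive one more edge
failure while building as little as possible. In the Connectivity Augmentation Problem
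(CAP), the input is a $\kappa$-edge-connected graph $G=(V,E)$ and a set
$L\subseteq\binom V2$ of \emph{links}. One has to select as few links as possible such that
adding them to $G$ yields a $(\kappa+1)$-edge-connected graph.

When $G$ is a tree, this is the Tree Augmentation Problem (TAP). By the cactus
representation of minimum cuts~\cite{DKL76}, approximating CAP is equivalent to approximating
the Cactus Augmentation Problem (CacAP). Here $G$ is a \emph{cactus}, that is, a connected
multigraph each of whose edges lies on exactly one cycle, and the target connectivity is three.

For TAP, the classical factor $2$~\cite{FJ81} was lowered to $1.5$ by combinatorial
arguments~\cite{EFKN09,KN16}, and then to $1.458$ by methods based on linear
programming~\cite{Adj19,FGKS18,GKZ18}. For CAP, Byrka, Grandoni, and Jabal
Ameli~\cite{BGJ20} were the first to go below $2$. Cecchetto, Traub, and
Zenklusen~\cite{CTZ21} then obtained the factor $1.393$, which has remained the best one for
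CAP. Smaller factors are known in two special cases. The same authors reach $1.29$ when all
links join leaves~\cite{CTZ24}, and a recent preprint of Kortsarz~\cite{Kor26} gives $4/3$ for TAP.

The algorithm of~\cite{CTZ21} reduces the problem to instances consisting of many pieces,
each of which can be solved exactly. The remaining difficulty is that a link between two
pieces is useful to both, so the pieces should agree on which of these links to buy.
In~\cite{CTZ21}, following~\cite{GKZ18}, the pieces sample their solutions independently from
a linear program, and links that turn out to be redundant are removed afterwards. We keep the
reduction and replace the rest by a local search that coordinates the pieces directly.

\subsection{Our results}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a deterministic polynomial-time
$(5/4+\eps)$-approximation algorithm for CAP.
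\end{theorem}

Theorem~\ref{thm:main} improves the factor for CAP from $1.393$, the factor for TAP from
$4/3$, and the factor for leaf-to-leaf instances from $1.29$. All its constants can be
checked by hand. We do not settle the approximability of these problems: they are known to
be APX-hard~\cite{KKL04}, but we have no evidence that $5/4$ is best possible. Our result is
for unit costs, and the exponent of the running time depends on $\eps$.

\subsection{Further related results}

For arbitrary link costs, Traub and Zenklusen gave $(1.5+\eps)$-approximations for
TAP~\cite{TZ22} and CAP~\cite{TZ23}. Cohen-Addad, Drygala, Klein, and
Svensson~\cite{CDKS26} recently reached $1.49$ for weighted TAP.

Several of our ingredients have precedents. Local search guided by a function other than the
objective is called non-oblivious~\cite{KMSV98}, and was brought to augmentation problems
in~\cite{TZ22}. Exchanges of bounded size for set packing were analyzed by Hurkens and
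Schrijver~\cite{HS89} and, with weights, by Arkin and Hassin~\cite{AH98}.
Section~\ref{sec:search} extends this type of analysis to our setting. Charging losses to link
endpoints that are not leaves is a central idea of the combinatorial algorithms for
TAP~\cite{EFKN09,KN16}, and the sets built in Section~\ref{sec:expand} generalize their stems.
Finally, our price update is an elementary instance of weakly calibrated forecasting in the
sense of Kakade and Foster~\cite{KF08}.

\subsection{Organization of paper}

Section~\ref{sec:overview} describes the approach and states its main components.
Section~\ref{sec:reduce} contains a preprocessing step. Section~\ref{sec:structure} translates
an optimal solution into the language of set packing, and Section~\ref{sec:search} analyzes the
local search. Section~\ref{sec:prices} shows how to choose the prices and completes the proof of
Theorem~\ref{thm:main}.

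\section{Overview of our approach}\label{sec:overview}

Let $(G=(V,E),L)$ be a feasible CacAP instance and $\OPT$ an optimal solution. Vertices of
degree two are called \emph{terminals}. The instance is \emph{$k$-wide} with \emph{center} $r$
if every connected component of $G-r$ contains at most $k$ terminals. We use the following three
results from~\cite{CTZ21} as black boxes. The second builds on~\cite{BFG14}.

\begin{theorem}[{\cite[Theorem~5, Lemma~3, and Section~3]{CTZ21}}]\label{thm:ctz}\leavevmode
\begin{enumerate}
\item\label{ctz:wide} Let $\alpha\ge1$ and $\eps>0$. An $\alpha$-approximation algorithm for
$\frac{64(8+3\eps)}{\eps^2}$-wide CacAP instances yields an $\alpha(1+\eps)$-approximation
algorithm for CacAP.
\item\label{ctz:fpt} CacAP with non-negative link costs and $p$ terminals can be solved in time
$3^p\poly(|V|)$.
\item\label{ctz:res} Given a $k$-wide instance and a link $\ell$, one can efficiently compute a
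$k$-wide \emph{residual instance} with fewer vertices such that a link set $F$ solves the
residual instance if and only if $F\cup\{\ell\}$ solves the original one.
\end{enumerate}
\end{theorem}

By part~\ref{ctz:wide}, Theorem~\ref{thm:main} is a consequence of the next statement.

\begin{theorem}\label{thm:wide}
For all fixed $k,N\in\mathbb Z_{\ge1}$, there is a deterministic polynomial-time
$(5/4+9/N)$-approximation algorithm for $k$-wide CacAP instances.
\end{theorem}

From now on, $k$ and $N$ are constants and the instance is $k$-wide with center $r$. Let $T$ be
the set of terminals other than $r$; the word terminal will only refer to these. Let
$V_1,\dots,V_q$ be the vertex sets of the components of $G-r$, which we call \emph{pieces}. For
$A\subseteq V$ we write $A_i=A\cap V_i$. By a \emph{cut} we always mean a set
$C\subseteq V\setminus\{r\}$ with $|\delta_E(C)|=2$. Every cut lies in a single piece. A link
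\emph{covers} a cut if exactly one of its endpoints is in the cut, and the solutions are the link
sets that cover all cuts. We write $ab$ for the link $\{a,b\}$, and $x(U)=\sum_{u\in U}x(u)$ for a
function or vector $x$.

\subsection{Recasting the problem as set packing}

For $X\subseteq V_i$, let $f_i(X)$ be the minimum number of links needed to cover all cuts in
$V_i$ that are disjoint from $X$. This value and a corresponding link set can be computed with
Theorem~\ref{thm:ctz}\ref{ctz:fpt}: contract $V\setminus V_i$ into $r$, and add a link of cost zero
from every vertex of $X$ to $r$. For $A\subseteq V\setminus\{r\}$, define
\[
c_i(A_i)=\max_{X\subseteq A_i}\big(f_i(X)+|X|\big)\qquad\text{and}\qquad c(A)=\sum_{i=1}^q c_i(A_i).
\]
We say that the vertices of $A$ are \emph{exposed}. With a budget of $c_i(A_i)$ links, piece $V_i$
can return one link for every exposed vertex whose cuts are covered by other means, no matter
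which vertices these are.

\begin{definition}[clusters and plans]
A \emph{cluster} is a set $Q\subseteq V\setminus\{r\}$ with $|Q|\ge2$ such that the cuts
intersecting $Q$ can be covered by at most $|Q|-1$ links. A \emph{plan} is a pair $(A,M)$, where
$A\subseteq V\setminus\{r\}$ satisfies $|A_i|\le k$ for all $i$, and $M$ is a family of pairwise
disjoint clusters contained in $A$. Its \emph{value} is $\val(A,M)=c(A)-|M|$. The plan is
\emph{small} if all clusters in $M$ have at most four vertices.
\end{definition}

For example, the endpoints of a link between two pieces form a cluster. Clusters with at most four
vertices can be listed by enumeration, together with their links.

\begin{lemma}\label{lem:plan}
From a small plan $(A,M)$, one can efficiently compute a solution with at most $\val(A,M)$ links.
\end{lemma}
\begin{proof}
Let $X$ be the union of the clusters in $M$. We cover the cuts intersecting $X$ with at most
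$|X|-|M|$ links, and all other cuts with $\sum_i f_i(X_i)\le c(A)-|X|$ links.
\end{proof}

Conversely, we need a plan that represents $\OPT$. One could expose the endpoints of all links that
$\OPT$ uses for two pieces. However, we will lose much more on an exposed non-terminal than on an
exposed terminal. We therefore trade non-terminals for terminals, at the expense of larger clusters.
This requires a mild preprocessing. A link is \emph{confined} to a set $U\subseteq T$ if both its
endpoints lie in some cut $C$ with $C\cap T\subseteq U$.

\begin{definition}[reduced instance]
An instance is \emph{reduced} if
\begin{enumerate}[label=(R\arabic*),leftmargin=3em]
\item\label{R1} no link incident to a terminal $t$ is confined to $\{t\}$, and
\item\label{R2} for any distinct terminals $t,t'$, some link incident to $t$ or $t'$ is not confined
to $\{t,t'\}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:reduce}
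It suffices to prove Theorem~\ref{thm:wide} for reduced instances.
\end{lemma}

\begin{proposition}\label{prop:structure}
Every reduced instance has a plan $(B,M^*)$ such that $M^*$ is a partition of $B$,
$\val(B,M^*)\le|\OPT|$, and
\begin{equation}\label{eq:budget}
2\sum_{Q\in M^*}(|Q|-1)+|T\setminus B|+3\,|B\setminus T|\ \le\ 2\,|\OPT|.
\end{equation}
\end{proposition}

\subsection{Local search with prices}\label{sec:overviewsearch}

Give each cluster the weight $w(Q)=\max\{5-|Q|,0\}$, and put $\gamma_Q=w(Q)/3$. For \emph{prices}
$s\in[0,1]^V$, the potential of a small plan is
\[
\Phi_s(A,M)=6\,c(A)-3\,s(A)-w(M).
\]
Let $K=5k\cdot9^N$. Two small plans $(A,M)$ and $(A',M')$ are \emph{neighbors} if $A\triangle A'$ is
contained in one piece and $|M\triangle M'|\le K$. A small plan is \emph{locally optimal for $s$} if
none of its neighbors has smaller potential.

\begin{proposition}\label{prop:search}
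Let $(A,M)$ be locally optimal for $s$, and let $(B,M^*)$ be a plan such that $M^*$ is a partition of
$B$. Then
\[
2\val(A,M)\ \le\ 2\val(B,M^*)+\sum_{u\in A\setminus B}s_u
+\sum_{Q\in M^*}\Big(2-2\gamma_Q+\sum_{u\in Q\setminus A}(\gamma_Q-s_u)\Big)+\frac{6|B|}{N}.
\]
\end{proposition}

\subsection{Reaching the factor $5/4$ by learning the prices}

To see where $5/4$ comes from, suppose that all clusters in $M^*$ are pairs of terminals, and that
non-terminals have price zero. Then Proposition~\ref{prop:search} charges $s_t$ for a terminal $t$
exposed only by us, and $1-s_t$ for one exposed only by the optimal plan. Our algorithm does not
know $B$, but it does see its own sets $A$. Suppose that, over many runs, it exposes $t$ with
frequency $a$ and uses the price $s_t=\min\{1,1/(4a)\}$. The average charge is then either $a s_t$
or $(1-a)(1-s_t)$, and both are at most $1/4$. As $|T|\le2|\OPT|$, this gives the factor $5/4$.

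The frequencies depend on the prices, of course. In Section~\ref{sec:prices} we resolve this
circularity by estimating $a$ with a moving average. Inequality~\eqref{eq:budget} will pay for the
larger clusters and for the non-terminals in $B$.

\section{Preprocessing the instance}\label{sec:reduce}

A vertex $v$ is an \emph{ancestor} of $u$ if every $u$-$r$ path in $G$ visits $v$. In particular, $v$
is its own ancestor, and the ancestors of a vertex form a chain. Let $D_v$ be the set of vertices that
have $v$ as an ancestor. We collect some standard facts.

\begin{lemma}\label{lem:cuts}
Let $C,C'$ be cuts and $v\ne r$.
\begin{enumerate}
\item\label{c:uncross} If $C\cap C'\neq\emptyset$, then $C\cap C'$ and $C\cup C'$ are cuts, and a link
covering one of them covers $C$ or $C'$.
\item\label{c:desc} $D_v$ is a cut and contains a terminal.
\item\label{c:down} If $v\in C$, then $D_v\subseteq C$.
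\item\label{c:inside} If $v\notin C$ and $C\cap D_v\ne\emptyset$, then $C\subseteq D_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~\ref{c:uncross} follows from submodularity of the cut function, and~\ref{c:desc} is shown
in~\cite[Section~3.3]{CTZ21}. For the last two parts, note that $G[V\setminus C]$ and $G[C]$ are
connected, and that every path from $D_v$ to $V\setminus D_v$ visits $v$.
\end{proof}

By~\ref{c:desc} and~\ref{c:down}, a link $tb$ with $t\in T$ and $b\ne r$ is confined to $\{t\}$ if and
only if $D_b\cap T=\{t\}$. Thus~\ref{R1} says that for each such link, $D_b$ contains a terminal other
than $t$.

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
If the instance is not reduced, we either delete a link without changing the optimum, or find a link
that belongs to some optimal solution. In the latter case we buy the link and continue with the
residual instance of Theorem~\ref{thm:ctz}\ref{ctz:res}. These steps preserve approximation factors,
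and only polynomially many of them can occur.

Suppose that $tb$ is confined to $\{t\}$. Then $b$ is an ancestor of $t$, and $tb$ covers exactly the
cuts that contain $t$ but not $b$. All of them lie in $D_b$. If some link at $t$ is not confined to
$\{t\}$, then its other endpoint is outside $D_b$. It therefore covers all these cuts, and we delete
$tb$. Otherwise, every link at $t$ leads to an ancestor of $t$. The one leading to the highest ancestor
can replace any of the others. As every solution has a link at $t$, it belongs to an optimal solution.

Now suppose that~\ref{R1} holds and that $t,t'$ violate~\ref{R2}. By~\ref{R1}, every link at $t$ leads
to an ancestor of $t'$, and vice versa. Hence these links only cover cuts containing $t$ or $t'$.
Moreover, every link at $t$ covers all cuts that contain $t$ but not $t'$, and symmetrically for $t'$.

A link $tb$ or $t'b$ covers a cut $C\supseteq\{t,t'\}$ if and only if $b\notin C$. By
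Lemma~\ref{lem:cuts}\ref{c:inside}, this is only possible if $b$ is a common ancestor of $t$ and $t'$.
Since the common ancestors form a chain, one link $\ell$, say at $t$, covers every cut
$C\supseteq\{t,t'\}$ that is covered by any link at $t$ or $t'$. If $tt'\in L$ and a solution does not
contain $tt'$, we can replace one of its links at $t$ and one at $t'$ by $tt'$ and $\ell$. If
$tt'\notin L$, we can replace one of its links at $t$ by $\ell$. So $tt'$ in the first case, and $\ell$
in the second, belongs to an optimal solution.
\end{proof}

\section{From an optimal solution to a plan}\label{sec:structure}

In this section we prove Proposition~\ref{prop:structure}, so the instance is reduced. For
$X\subseteq V$ and $F\subseteq L$, call a cut \emph{open} if it is disjoint from $X$ and not covered by
$F$. We say that $X$ \emph{secures} a vertex \emph{via} $F$ if the vertex lies in no open cut. The
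following rules are immediate, using Lemma~\ref{lem:cuts}\ref{c:down} for the first one.
\begin{enumerate}[label=(S\arabic*),leftmargin=3em]
\item\label{S1} The vertices of $X$ are secured, and so is every ancestor of a secured vertex.
\item\label{S2} If one endpoint of a link in $F$ is secured, then so is the other.
\item\label{S3} The open cuts do not change if we add secured vertices to $X$, or add to $F$ links with
two secured endpoints.
\end{enumerate}

\subsection{Shared links and their ports}

A \emph{split} is a tuple $(F_1,\dots,F_q)$ of link sets such that $F_i$ covers all cuts in $V_i$,
$|\bigcup_iF_i|=|\OPT|$, and $\sum_i|F_i|$ is minimum subject to these two conditions. In a split, each
$F_i$ is an inclusion-wise minimal cover of the cuts in $V_i$. A link lying in two sets $F_i$ and $F_j$
is \emph{shared}. It has one endpoint in $V_i$ and one in $V_j$, and we call these endpoints
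\emph{ports}. By minimality, each port $v$ belongs to exactly one shared link $\ell_v$.

Let $v\in V_i$ be a port. By minimality of $F_i$, some cut contains $v$ and is not covered by
$F_i\setminus\{\ell_v\}$. Such cuts are closed under intersection, so there is a smallest one, $C_v$. Let
$T_v=T\cap C_v$, and let $J_v$ be the set of links in $F_i$ with both endpoints in $C_v$. Every link of
$F_i\setminus\{\ell_v\}$ with an endpoint in $C_v$ belongs to $J_v$.

\begin{lemma}\label{lem:ports}\leavevmode
\begin{enumerate}
\item\label{p:disj} The cuts $C_v$ of different ports are disjoint.
\item\label{p:conn} $J_v$ covers every cut that intersects $C_v$ without containing it. Hence each vertex
of $C_v$ secures all of $C_v$ via $J_v$.
\item\label{p:two} If $v\notin T$, then every terminal in $T_v$ is an endpoint of a link in $J_v$, and
$|T_v|\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{p:disj} Let $u,v\in V_i$ be distinct ports. Then $u\notin C_v$, because $\ell_u$ does not cover
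$C_v$. Similarly, $v\notin C_u$. If $C_u\cap C_v$ were nonempty, it would be a cut that no link of $F_i$
other than $\ell_u$ and $\ell_v$ can cover. But neither of these has an endpoint in it.

\ref{p:conn} If $C$ is such a cut, then $C\cap C_v$ is a cut strictly inside $C_v$. It is covered by
$F_i\setminus\{\ell_v\}$: by the choice of $C_v$ if it contains $v$, and because $\ell_v$ does not cover
it otherwise. The covering link lies in $J_v$, so it also covers $C$.

\ref{p:two} Apply~\ref{p:conn} to the cut $\{t\}$ for $t\in T_v$. The resulting link is confined to
$T_v$, so $|T_v|\ge2$ by~\ref{R1}.
\end{proof}

We call a port $v$ \emph{bad} if $v\notin T$ and $|J_v|=|T_v|=2$.

\begin{lemma}\label{lem:nobad}
There is a split without bad ports.
\end{lemma}
\begin{proof}
Take a split with the fewest bad ports, and suppose that $v\in V_i$ is bad, with $T_v=\{t,t'\}$.
By~\ref{R2} and symmetry, some link $\ell^*=tb^*$ is not confined to $\{t,t'\}$. Then $b^*\notin C_v$, and
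hence $\ell^*\notin F_i$. Write $J_v=\{\ell_1,\ell_2\}$ with $\ell_2=t'b$. By~\ref{R1}, $b$ is an ancestor
of $t$. We claim:
\begin{equation}\label{eq:loose}
\text{a cut $C$ that intersects $C_v$ and is covered by neither $\ell^*$ nor $\ell_2$ contains
$C_v\cup\{b^*\}$.}
\end{equation}
Indeed, $C$ contains $t$ or $t'$ by Lemma~\ref{lem:cuts}. If it contains $t'$, then it contains $b$ and
hence $t$. So $t\in C$ in any case, and thus $b^*\in C$. For $u\in C_v$ we have $b^*\notin D_u$. By
Lemma~\ref{lem:cuts}\ref{c:inside}, $u\in C$ whenever $C$ intersects $D_u$. This shows $b\in C$, so
$t'\in C$. Since every $u\in C_v$ is an ancestor of $t$ or $t'$, it then shows $C_v\subseteq C$.

By~\eqref{eq:loose}, every cut covered by $\ell_1$ is covered by $\ell^*$ or $\ell_2$. So we may replace
$\ell_1$ by $\ell^*$ in $F_i$. The link $\ell^*$ is in no other $F_j$, as the union would otherwise become
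a solution smaller than $\OPT$. We thus obtain a split with the same shared links. Denote its cuts by
$C'_u$.

By~\eqref{eq:loose}, $C'_v\supseteq C_v\cup\{b^*\}$. Since $\ell^*$ is not confined to $\{t,t'\}$, the cut
$C'_v$ contains a third terminal, and $v$ is no longer bad. For any other port $u\in V_i$, the cut $C'_u$ is
disjoint from $C'_v$, so it contains no endpoint of $\ell_1$ or $\ell^*$. The minimality of $C_u$ gives
$C_u\subseteq C'_u$, and then the minimality of $C'_u$ gives $C_u=C'_u$. So $T_u$ and $J_u$ are unchanged.
The new split has fewer bad ports, a contradiction.
\end{proof}

\subsection{Trading a port for terminals}\label{sec:expand}

Fix a split without bad ports. For a port $v\notin T$, let $\omega_v=2|J_v|-|T_v|$. Assign each terminal of
$T_v$ to one incident link of $J_v$, which is said to \emph{own} it. Then $\omega_v$ counts the endpoints of
links in $J_v$ that are not owned by their link. If $\omega_v\ge3$, these endpoints will pay for exposing
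$v$. Otherwise we use the following lemma.

\begin{lemma}\label{lem:expand}
Let $v\notin T$ be a port with $\omega_v\le2$. There is a nonempty set $H\subseteq J_v$ such that the set $S$
of terminals owned by $H$ satisfies $|S|=|H|+1$ and
\begin{enumerate}
\item\label{e:fwd} $v$ secures $S$ via $H$;
\item\label{e:back} for every nonempty $X\subseteq S$, there is $Z\subseteq H$ with $|Z|\ge|X|-1$ such that
$X$ secures $C_v$ via $J_v\setminus Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $|T_v|\le|J_v|$, then $2\ge\omega_v\ge|J_v|\ge|T_v|\ge2$, and $v$ is bad. Hence $|T_v|>|J_v|$, which means
$|J_v|\ge\omega_v+1$. Call a link \emph{full} if it owns two terminals. To prove~\ref{e:back}, it suffices to
show that $X$ secures all endpoints of $Z$ via $J_v\setminus Z$, by~\ref{S3} and
Lemma~\ref{lem:ports}\ref{p:conn}.

We build $H$ one link at a time. Let $W$ consist of $v$ and the endpoints of the current set $H$. We maintain
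that $v$ secures $W$ via $H$, which gives~\ref{e:fwd}.

\medskip\noindent\textbf{Growing toward a terminal.}
Let $x\in T_v$ be a terminal not owned by $H$. We show that one can add a link $\ell\in J_v\setminus H$ that has
an endpoint $a$ with the following properties.
\begin{enumerate}[label=(G\arabic*),leftmargin=3em]
\item\label{G1} $a\in D_b$ for every ancestor $b\in W$ of $x$.
\item\label{G2} Either $\ell$ owns $a$, or $a$ is not an ancestor of any vertex in $W$.
\end{enumerate}
If $x\in W$, take the owner of $x$ and $a=x$; the invariant is kept by~\ref{S2}. Otherwise, let $C$ be the largest
cut that contains $x$ and is disjoint from $W$. By Lemma~\ref{lem:ports}\ref{p:conn}, there is a link
$\ell=aa'\in J_v$ with $a\in C$ and $a'\notin C$. Clearly $\ell\notin H$. By the maximality of $C$ and
Lemma~\ref{lem:cuts}\ref{c:uncross}, every cut containing both $a$ and $a'$ intersects $W$. So $W$ secures $a$ and
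$a'$ via $\{\ell\}$, and the invariant is kept. Properties~\ref{G1} and~\ref{G2} follow from parts~\ref{c:inside}
and~\ref{c:down} of Lemma~\ref{lem:cuts}.

\medskip
Start with $H=\emptyset$ and grow toward any terminal of $T_v$ to get a link $\ell_1$. If $\ell_1$ is full, let
$H=\{\ell_1\}$, and take $Z=H$ if $|X|=2$ and $Z=\emptyset$ otherwise. Two cases remain.

\medskip\noindent\textbf{Case 1:} $\ell_1=bb'$ owns no terminal.

Then $\omega_v=2$, so $|J_v|\ge3$ and all other links are full. Grow toward a terminal in $D_b$ to get $\ell_2$. If
$\ell_2$ has no endpoint in $D_{b'}$, grow toward a terminal in $D_{b'}$ to get $\ell_3$. Otherwise get $\ell_3$ by
growing toward any terminal not owned by $\ell_2$. Let $H=\{\ell_1,\ell_2,\ell_3\}$. Then $|S|=4$, and by~\ref{G1},
both $b$ and $b'$ are ancestors of terminals in $S$.

Let $Z$ contain the full links of $H$ with both endpoints in $X$. If $X$ contains endpoints of both $\ell_2$ and
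$\ell_3$, add $\ell_1$ to $Z$. In that case $S$ is secured by~\ref{S2}, and so are $b$ and $b'$ by~\ref{S1}. We have
$|Z|=|X|-1$.

\medskip\noindent\textbf{Case 2:} $\ell_1$ owns exactly one terminal.

Then every link of $J_v$ owns a terminal, and at most two links are not full. Write a chosen link $\ell_j$ that is not
full as $t_jb_j$, where $t_j$ is the terminal it owns. As long as the last link $\ell_j$ is not full and $D_{b_j}$
contains a terminal that is not yet owned, grow toward this terminal to get $\ell_{j+1}$. By~\ref{G1}, $b_j$ is an
ancestor of an endpoint of $\ell_{j+1}$. By~\ref{R1}, the process does not stop at $j=1$.

Suppose first that it ends with a full link, and let $H$ consist of the chosen links. Then $|S|=|H|+1$. Let $\ell_j$ be
the last link that owns a terminal of $X$. Let $Z$ contain all earlier links that own a terminal of $X$, and also
$\ell_j$ if it owns two terminals of $X$. Then $|Z|=|X|-1$, and both endpoints of $\ell_j$ are secured. If both
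endpoints of $\ell_{h+1}$ are secured, then so is $b_h$ by~\ref{S1}. So is $t_h$, because either $t_h\in X$ or
$\ell_h\notin Z$. By downward induction, all endpoints of $Z$ are secured.

Otherwise, the process stops at $j=2$ with $\ell_2$ not full and $D_{b_2}\cap T\subseteq\{t_1,t_2\}$. By~\ref{R1}, $b_2$
is an ancestor of $t_1$. By~\ref{G2}, the endpoint $a$ of $\ell_2$ found in the growing step is therefore $t_2$, and so
$b_1$ is an ancestor of $t_2$. Since $\omega_v=2$, we have $|J_v|\ge3$, and we can grow once more to get a full link
$\ell_3$. Let $H=\{\ell_1,\ell_2,\ell_3\}$, so that $|S|=4$.

Let $Z$ consist of the links of $H$ all of whose owned terminals are in $X$. Then $|Z|\ge|X|-1$. If $\ell_1\in Z$, then
$t_1\in X$ secures $b_2$. Hence $t_2$ is secured, because either $t_2\in X$ or $\ell_2\notin Z$, and so is its ancestor
$b_1$. The case $\ell_2\in Z$ is symmetric, and if $\ell_3\in Z$, its endpoints are in $X$.
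\end{proof}

\subsection{Proof of Proposition~\ref{prop:structure}}

For each port $v\notin T$ with $\omega_v\le2$, let $H_v$ and $S_v$ be the sets given by Lemma~\ref{lem:expand}. For every
other port, let $H_v=\emptyset$ and $S_v=\{v\}$. In all cases $S_v\subseteq C_v$, $|S_v|=|H_v|+1$, and
properties~\ref{e:fwd} and~\ref{e:back} of Lemma~\ref{lem:expand} hold; for $S_v=\{v\}$ this is
Lemma~\ref{lem:ports}\ref{p:conn}. Define
\[
B=\bigcup_{v\text{ port}}S_v\qquad\text{and}\qquad M^*=\{S_u\cup S_v: uv\text{ is a shared link}\}.
\]
The cuts $C_v$ are disjoint and $|S_v|\le|T_v|$. So $|B_i|\le k$, and $M^*$ is a partition of $B$. For a shared link $uv$,
the $|S_u|+|S_v|-1$ links in $\{uv\}\cup H_u\cup H_v$ cover all cuts intersecting $S_u\cup S_v$. Indeed, a cut intersecting
$S_v$ is covered by $uv$ if it contains $v$, and by $H_v$ otherwise. Hence $(B,M^*)$ is a plan.

To bound its value, let $X\subseteq B_i$. For each port $v$ with $X\cap S_v\neq\emptyset$, delete from $F_i$ the link
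$\ell_v$ and the set $Z$ that Lemma~\ref{lem:expand}\ref{e:back} provides for $X\cap S_v$. This deletes at least $|X|$ links.
Consider a cut in $V_i$ that is disjoint from $X$ and was covered by a deleted link. It intersects the corresponding cut $C_v$,
so it is still covered by $J_v\setminus Z$. Thus $f_i(X)+|X|\le|F_i|$ for all $X\subseteq B_i$, and
\[
\val(B,M^*)\ \le\ \sum_i|F_i|-|M^*|\ =\ \Big|\bigcup_iF_i\Big|\ =\ |\OPT|.
\]

Finally, the shared links and the sets $H_v$ together contain $\sum_{Q\in M^*}(|Q|-1)$ links. We count the endpoints of the
remaining links of $\bigcup_iF_i$, with multiplicity. Every terminal $t\in T\setminus B$ is such an endpoint. If $t\in T_v$ for a
port with $H_v\ne\emptyset$, this is witnessed by its owner. Otherwise it is witnessed by any link of $F_i$ at $t$, where
$t\in V_i$; this link is not shared, since ports that are terminals lie in $B$. Every $v\in B\setminus T$ is a port with
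$H_v=\emptyset$ and $\omega_v\ge3$. Hence $J_v$ provides three further endpoints in $C_v$, beyond one for each terminal of $T_v$.
This proves~\eqref{eq:budget}.\qed

\section{Analyzing the local search}\label{sec:search}

In this section we prove Proposition~\ref{prop:search}. The idea is to let each piece in turn switch from $A_i$ to $B_i$. A switch
may force us to remove clusters from $M$. We limit the resulting loss by continuing each removal with a bounded sequence of
exchanges.

Let $O$ be the family of clusters in $M^*$ that have at most four vertices and are contained in $A$. We treat members of $M$ and $O$
as distinct even if they are equal as sets.

\subsection{The net cost of freeing a vertex}

A \emph{combination} is a vector $\mu\in\mathbb Z_{\ge0}^{M\cup O}$, and
\[
\gain(\mu)=\sum_{Q\in O}\mu_Qw(Q)-\sum_{P\in M}\mu_Pw(P).
\]
Let $x$ be a vertex of a cluster $P\in M$. The \emph{slack} of $\mu$ at $x$ is $\mu_P-\mu_Q$ if $x$ lies in some $Q\in O$, and
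$\mu_P$ otherwise. Slacks are only defined at such vertices $x$. We call $\mu$ \emph{valid} if all its slacks are non-negative.
\emph{Applying} a valid combination means removing from $M$ the members of $M$ in its support, and adding the members of $O$ in its
support. The result is again a family of disjoint clusters in $A$.

\begin{lemma}\label{lem:levels}
If $\mu$ is valid and $\|\mu\|_1\le K$, then $\gain(\mu)\le0$, and applying $\mu$ changes $w(M)$ by at least $\gain(\mu)$.
\end{lemma}
\begin{proof}
The vector $\mu$ is the sum of the incidence vectors $\chi^j$ of its level sets $\{\mu\ge j\}$ for $j\ge1$. Each $\chi^j$ is valid,
and applying it leads to a neighbor of $(A,M)$. So $\gain(\chi^j)\le0$ by local optimality. Hence $\gain(\mu)\le\gain(\chi^1)\le0$,
and $\gain(\chi^1)$ is the change in weight caused by applying $\mu$.
\end{proof}

For $x\in A$ and $d\ge0$, we define integers $m_d(x)$ and $n_d(x)$ by $n_0(x)=0$ and
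\begin{align}
m_d(x)&=w(P)-n_d(P\setminus\{x\})&&\text{if }x\in P\in M,\label{eq:m}\\
n_{d+1}(x)&=\max\{0,\ w(Q)-m_d(Q\setminus\{x\})\}&&\text{if }x\in Q\in O.\label{eq:n}
\end{align}
If there is no such $P$, then $m_d(x)=0$, and if there is no such $Q$, then $n_{d+1}(x)=0$. Informally, $m_d(x)$ is the net cost of
freeing $x$ by exchanges of depth $d$, and $n_d(x)$ is what one could gain if $x$ were free. By induction, $n_d(x)$ is non-decreasing
and $m_d(x)$ is non-increasing in $d$.

\begin{lemma}\label{lem:messages}
Let $x\in A$ and $0\le d<N$. There is a valid combination $\mu^{d,x}$ with gain $-m_d(x)$ and $\|\mu^{d,x}\|_1\le9^N$ whose support
contains the cluster of $M$ containing $x$, if there is one. Moreover, $0\le n_d(x)\le m_d(x)\le3$.
\end{lemma}
\begin{proof}
Let $e_P$ and $e_Q$ denote unit vectors. Following~\eqref{eq:m} and~\eqref{eq:n}, set $\nu^{0,x}=0$ and
\[
\mu^{d,x}=e_P+\sum_{y\in P\setminus\{x\}}\nu^{d,y},\qquad
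\nu^{d+1,x}=e_Q+\sum_{y\in Q\setminus\{x\}}\mu^{d,y}.
\]
Here we set $\mu^{d,x}=0$ instead if $P$ does not exist, and $\nu^{d+1,x}=0$ instead if $n_{d+1}(x)=0$. By induction, the gains of
$\mu^{d,x}$ and $\nu^{d,x}$ are $-m_d(x)$ and $n_d(x)$. Their slacks at $x$, if defined, are at least $1$ and at least $-1$,
respectively, and all their other slacks are non-negative. Their norms are at most $(3\cdot9^d-1)/2$ and $(9^d-1)/2$. In particular,
$\mu^{d,x}$ has the claimed properties. Moreover, $\mu^{d,x}+\nu^{d,x}$ is valid and has norm at most $K$. So $n_d(x)\le m_d(x)$ by
Lemma~\ref{lem:levels}. The other two bounds are clear.
\end{proof}

\subsection{A charging argument}

\begin{lemma}\label{lem:charge}
There is $d<N$ such that every set $Y\subseteq A$ that is disjoint from all clusters in $O$ satisfies
\[
m_d(Y)\ \le\ 6|M|-2w(O)+18|B|/N.
\]
\end{lemma}
\begin{proof}
The integers $n_d(x)$ for $0\le d\le N$ are non-decreasing in $d$, lie between $0$ and $3$, and vanish outside $B$. So there is $d<N$
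for which $n_{d+1}(x)\neq n_d(x)$ holds for at most $3|B|/N$ vertices. Write $m=m_d$ and $n=n_d$. Call $Q\in O$ \emph{stable} if it
contains none of these vertices. The \emph{type} of $x\in A$ is the pair $(m(x),n(x))$, and its \emph{charge} is
\[
\varphi(x)=m(x)+n(x)+\begin{cases}+1/3&\text{if $x$ has type }(1,0),\\-1/3&\text{if $x$ has type }(3,2),\\0&\text{otherwise.}\end{cases}
\]
Note that $\varphi(x)\ge m(x)\ge0$. If $x$ is in no cluster of $M$, then $\varphi(x)=0$ by Lemma~\ref{lem:messages}.

First we show $\varphi(P)\le6$ for all $P\in M$. By~\eqref{eq:m}, we have $m(x)=w(P)-n(P)+n(x)$ for $x\in P$. Thus
\[
m(P)+n(P)=|P|\,w(P)-(|P|-2)\,n(P).
\]
If $|P|=2$, this equals $6$. One vertex has type $(1,0)$ exactly if the other has type $(3,2)$, so the corrections cancel. If $|P|=3$, it
equals $6-n(P)$. Type $(1,0)$ occurs only if $n(P)=1$, and then at most twice, so $\varphi(P)\le6$. If $|P|=4$, then
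$\varphi(P)\le4+4/3$.

Next we show $\varphi(Q)\ge2w(Q)$ for every stable $Q\in O$. By~\eqref{eq:n} and stability,
\[
n(x)=\max\{0,\ w(Q)-m(Q)+m(x)\}\qquad\text{for all }x\in Q.
\]
If $Q=\{x,y\}$, then $n(x)=3-m(y)$ and $n(y)=3-m(x)$. The corrections cancel as before, and $\varphi(Q)=6$. Now let $|Q|\ge3$. Since
$n\le m$, we have $m(Q)\ge w(Q)$. If equality holds, then $n=m$ on $Q$ and $\varphi(Q)=2w(Q)$. If $m(Q)\ge2w(Q)$, we are done as well. The
only remaining case is $|Q|=3$ and $m(Q)=3$. Then either all three vertices have type $(1,0)$, or one has type $(2,1)$ or $(3,2)$ and hence
charge at least $m(x)+1$. Either way, $\varphi(Q)\ge4=2w(Q)$.

At most $3|B|/N$ clusters of $O$ are unstable, and each has $2w(Q)\le6$. Therefore
\[
m(Y)\ \le\ \varphi(A)-\sum_{Q\in O}\varphi(Q)\ \le\ 6|M|-2w(O)+18|B|/N.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:search}}

Fix $d$ as in Lemma~\ref{lem:charge}. Let $O_i$ be the family of clusters in $M^*$ that have at most four vertices and exactly one vertex
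outside $A$, with this vertex lying in $V_i$. Let
\[
Y_i=(A_i\setminus B_i)\cup\bigcup_{Q\in O_i}(Q\cap A).
\]
The sets $Y_i$ are pairwise disjoint and disjoint from all clusters in $O$. Also, $|O_i|\le k$ and $|Y_i|\le4k$.

Apply the valid combination $\sum_{x\in Y_i}\mu^{d,x}$. This removes all clusters of $M$ that intersect $Y_i$. By Lemma~\ref{lem:levels}, it
changes the weight by at least $-m_d(Y_i)$. Now add the clusters of $O_i$, and replace $A_i$ by $B_i$. The clusters are pairwise disjoint.
They also lie in the new exposed set, because the remaining members of $M$ avoid $A_i\setminus B_i$, and the added ones lie in
$(A\cap B)\cup B_i$. At most $4k\cdot9^N+k\le K$ clusters have changed, so we have constructed a neighbor of $(A,M)$. Local optimality gives
\[
0\ \le\ 6\big(c_i(B_i)-c_i(A_i)\big)-3\big(s(B_i)-s(A_i)\big)-w(O_i)+m_d(Y_i).
\]
Summing over $i$ and using Lemma~\ref{lem:charge} with $Y=\bigcup_iY_i$, we obtain
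\[
6\val(A,M)\ \le\ 6\,c(B)+3\,s(A\setminus B)-3\,s(B\setminus A)-\Big(2w(O)+\sum_iw(O_i)\Big)+\frac{18|B|}N.
\]
The term in parentheses is at least $\sum_{Q\in M^*}w(Q)\,(2-|Q\setminus A|)$. Indeed, a cluster of $M^*$ outside $O\cup\bigcup_iO_i$ has
$w(Q)=0$ or $|Q\setminus A|\ge2$. Dividing by $3$ and substituting $c(B)=\val(B,M^*)+|M^*|$ yields the proposition.\qed

\section{Learning the prices}\label{sec:prices}

Define $\sigma\colon[0,1]\to[0,1]$ by $\sigma(a)=1$ for $a\le1/4$ and $\sigma(a)=1/(4a)$ for $a\ge1/4$. This function is $4$-Lipschitz. Our
algorithm for reduced $k$-wide instances is the following.
\begin{enumerate}[label=(\arabic*)]
\item Set $a_t=0$ for all $t\in T$.
\item Repeat $N^2$ times:
\begin{enumerate}[label=(\alph*)]
\item Set $s_t=\sigma(a_t)$ for $t\in T$, and $s_u=0$ for $u\in V\setminus T$.
\item Starting from $(\emptyset,\emptyset)$, move to neighbors of smaller potential $\Phi_s$ until a locally optimal plan $(A,M)$ is reached.
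\item For each $t\in T$, replace $a_t$ by $a_t+(z-a_t)/N$, where $z=1$ if $t\in A$ and $z=0$ otherwise.
\end{enumerate}
\item Apply Lemma~\ref{lem:plan} to a plan of smallest value among the $N^2$ local optima.
\end{enumerate}
The algorithm runs in polynomial time. A small plan has polynomially many neighbors, and $\Phi_s$ can be evaluated efficiently because
$|A_i|\le k$. All prices belong to a finite set of rationals that depends only on $N$. So each move decreases the potential by at least a
positive constant, and the potential is polynomially bounded in absolute value.

The next lemma shows that the prices are good on average, whatever the local search returns. Let $\lambda(0)=0$, and let
$\lambda(\gamma)=(\sqrt\gamma-1/2)^2$ for $\gamma\in(0,1]$.

\begin{lemma}\label{lem:learn}
Let $z_1,\dots,z_{N^2}\in\{0,1\}$, $a_1=0$, and $a_{j+1}=a_j+(z_j-a_j)/N$. Then, for all $\gamma\in[0,1]$,
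\[
\frac1{N^2}\sum_{j=1}^{N^2}\sigma(a_j)\,z_j\le\frac14+\frac3N\qquad\text{and}\qquad
\frac1{N^2}\sum_{j=1}^{N^2}\big(\gamma-\sigma(a_j)\big)(1-z_j)\le\lambda(\gamma)+\frac3N.
\]
\end{lemma}
\begin{proof}
All $a_j$ lie in $[0,1]$. Let $g\colon[0,1]\to[-1,1]$ be $4$-Lipschitz. Then $g(a_j)(z_j-a_j)/N$ differs from $\int_{a_j}^{a_{j+1}}g$ by at most
$2/N^2$. The integrals telescope to a number of absolute value at most $1$. Hence
\[
\frac1{N^2}\,\Big|\sum_{j}g(a_j)(z_j-a_j)\Big|\ \le\ \frac3N.
\]
Taking $g=\sigma$ and $g=\gamma-\sigma$, we may replace $z_j$ by $a_j$ in both averages, with an error of at most $3/N$. For the first claim, note
that $a\,\sigma(a)\le1/4$. For the second, $(\gamma-\sigma(a))(1-a)\le0$ if $\gamma=0$ or $a\le1/4$. Otherwise, the inequality of arithmetic and
geometric means gives
\[
\Big(\gamma-\frac1{4a}\Big)(1-a)=\gamma+\frac14-\gamma a-\frac1{4a}\ \le\ \gamma+\frac14-\sqrt\gamma=\lambda(\gamma).\qedhere
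\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wide}]
By Lemma~\ref{lem:reduce}, we may assume that the instance is reduced. Let $(B,M^*)$ be the plan from Proposition~\ref{prop:structure}. We average
the inequality of Proposition~\ref{prop:search} over the $N^2$ rounds and bound the contribution of each vertex.

By Lemma~\ref{lem:learn}, a terminal outside $B$ contributes at most $1/4+3/N$, and a terminal in a cluster $Q\in M^*$ contributes at most
$\lambda(\gamma_Q)+3/N$. Non-terminals have price zero. So those outside $B$ contribute nothing, and one in $Q\in M^*$ contributes at most
$\gamma_Q\le\lambda(\gamma_Q)+3/4$. The last inequality holds because $\gamma_Q\le2/3$, or else $\gamma_Q=1$ and $\lambda(1)=1/4$. Hence the
smallest value $\mathrm{ALG}$ among the local optima satisfies
\[
2\,\mathrm{ALG}\ \le\ 2|\OPT|+\sum_{Q\in M^*}\big(2-2\gamma_Q+|Q|\,\lambda(\gamma_Q)\big)+\frac{|T\setminus B|}4+\frac{3|B\setminus T|}4
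+\frac{3|T|+6|B|}N.
\]
Using $\sqrt{2/3}\le5/6$ and $\sqrt{1/3}\le2/3$, we bound the terms of the sum as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|cccc}
|Q|&2&3&4&\ge5\\\hline
\gamma_Q&1&2/3&1/3&0\\
\text{upper bound on }\lambda(\gamma_Q)&1/4&1/9&1/36&0\\
\text{upper bound on }2-2\gamma_Q+|Q|\,\lambda(\gamma_Q)&1/2&1&13/9&2
\end{array}
\]
In every column, the last entry is at most $(|Q|-1)/2$. We have $|T|\le2|\OPT|$ because every terminal is an endpoint of a link in $\OPT$, and
$|B|\le2|\OPT|$ by~\eqref{eq:budget}. Applying~\eqref{eq:budget} once more,
\begin{align*}
2\,\mathrm{ALG}\ &\le\ 2|\OPT|+\frac14\Big(2\sum_{Q\in M^*}(|Q|-1)+|T\setminus B|+3|B\setminus T|\Big)+\frac{18}N|\OPT|\\
&\le\ \Big(\frac52+\frac{18}N\Big)|\OPT|.
\end{align*}
By Lemma~\ref{lem:plan}, the algorithm returns a solution with at most $(5/4+9/N)\,|\OPT|$ links.
\end{proof}

Together with Theorem~\ref{thm:ctz}\ref{ctz:wide}, this proves Theorem~\ref{thm:main}.

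\end{document}
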